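\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Localizable solutions to the 3D Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth stationary solutions to the 3D Euler equation whose pressure is constant on streamlines. Such solutions can be cut off in the manner of Gavrilov, and they include the isodynamic equilibria of plasma physics. We prove that every compactly supported solution of this kind is axisymmetric on each connected component of the set where the velocity is nonzero. More generally, if the streamlines are complete and the vorticity is bounded along each of them, then the flow has a continuous Euclidean symmetry on each component of the set where the pressure gradient is nonzero. When the speed is a function of the pressure the result is purely local: it needs no boundary conditions, compactness, or analyticity. The proof follows transported quantities along the streamlines, which are geodesics of the pressure surfaces, and gives an explicit formula for the Killing field.
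\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solutions $V,P\in C^\infty(\cD)$ of the stationary Euler system
\begin{equation}\label{e:ES}
V\cdot\n V+\n P=0,\qquad \diver V=0
\end{equation}
in an open set $\cD\subset\R^3$, subject to the additional condition
\begin{equation}\label{e:loc}
V\cdot\n P=0.
\end{equation}
They are called \emph{localizable}, because for any function $\varphi$ the field $\varphi(P)V$ is again a solution, with pressure $\int\varphi^2(P)\,dP$. We call a localizable solution \emph{isodynamic} if its vorticity $\Omega=\curl V$ also satisfies $\Omega\cdot\n P=0$. Where $\n P\neq0$, this means that $|V|$ is locally a function of $P$. A solution is \emph{symmetric} on an open set if there is a nonzero Killing field $K$ of $\R^3$ such that $[K,V]=0$ and $K\cdot\n P=0$ there. The symmetry can be a translation, a rotation, or a screw motion. The question we address is whether localizable solutions have to be symmetric.

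The question has arisen in three settings. The oldest is the description of flows whose speed is constant on each streamline, a condition equivalent to \eqref{e:loc}. It goes back to Hamel in the irrotational case, which was settled by Marris \cite{marris}, and to Gilbarg and Prim \cite{gilbarg,prim}. The second is plasma confinement. Palumbo \cite{palumbo} found axisymmetric magnetostatic equilibria whose field strength is constant on flux surfaces, and the expectation that there are no others is a case of Grad's conjecture \cite{grad}. The third is the construction by Gavrilov \cite{gavrilov} of smooth compactly supported solutions to \eqref{e:ES}, further explained by Constantin, La and Vicol \cite{CLV}. These are cutoffs of an axisymmetric localizable flow, and one would like to know if the same device can produce anything without symmetry.

Two earlier works are closest to ours. Schief \cite{schief} related the isodynamic case to the binormal motion of curves, and used travelling waves of that motion to construct helical and axisymmetric examples. Recently, Peralta-Salas and Slobodeanu \cite{PS} proved that \emph{real analytic} localizable flows in a bounded domain are axisymmetric. A nonzero compactly supported field is never analytic, and localizable solutions need not be analytic even where they do not vanish, see Section~\ref{s:ex}. To our knowledge the smooth case has remained open, as has the local problem for isodynamic flows.

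We prove that every smooth isodynamic solution is symmetric on each connected component of $\{\n P\neq0\}$, Theorem~\ref{t:main}. This is a local statement with no further hypotheses. It applies in particular to all flows of constant speed and to all localizable Beltrami flows. A general localizable solution is isodynamic as soon as its trajectories exist for all positive times and the vorticity grows sublinearly along them, so the same conclusion holds for it, Theorem~\ref{t:global}. It follows that a compactly supported localizable solution is axisymmetric on each component of $\{V\neq0\}$, Corollary~\ref{c:compact}, and that the symmetry predicted by Grad holds for smooth equilibria whose field strength is constant on field lines, Corollary~\ref{c:grad}.

The method comes from Shvydkoy's study of homogeneous solutions \cite{shv}. In \cite[Proposition 4.1]{shv} he considers flows tangent to concentric spheres. The Bernoulli function, the speed and the pressure are then all transported, which forces geodesic motion and eventually a rotational symmetry. Elsewhere in \cite[Section 4]{shv} he follows transport identities along orbits until they contradict a bound or a sign. We use both ideas, with the unknown level surfaces of $P$ in place of the spheres. The streamlines are geodesics of these surfaces. Along them the squared rate of strain of the normalized flow turns out to be an affine function of arclength, Lemma~\ref{l:strain}. Being positive, it ought to be constant. In a local problem there is no long orbit on which to see this, so we derive a closed ODE on a single streamline and continue its solution beyond the fluid domain. This shows that every pressure surface is swept out by a travelling wave, which is the converse of the construction in \cite{schief}. The symmetries of the individual surfaces then combine into one Killing field, given by \eqref{e:K}.

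We do not settle the purely local problem for localizable flows that are not isodynamic, and we make no claim about compactly supported solutions that violate \eqref{e:loc}.

\section{Equations on a pressure surface and examples}\label{s:eq}

With the Bernoulli function $H=|V|^2+2P$, the system \eqref{e:ES} gives
\begin{equation}\label{e:H}
V\times\Omega=\tfrac12\n H,\qquad [V,\Omega]=0.
\end{equation}
In particular $V\cdot\n H=\Omega\cdot\n H=0$. So, for a localizable solution $H$, $P$ and $|V|$ are all transported. Since the flow of $V$ preserves $P$, it preserves the set $\{\n P=0\}$ and its complement. In the former set the acceleration vanishes, and the trajectories are rest points or straight lines. In the latter, $V\neq0$. From \eqref{e:H} we also find
\[
\n|V|^2\times\n P=\n H\times\n P=-2(\Omega\cdot\n P)\,V,
\]
which shows that the two descriptions of isodynamic solutions given above agree.

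The next observation combines Ertel's theorem with the helicity balance.

\begin{proposition}\label{p:iso}
Let $V,P$ be localizable. Suppose that a trajectory $X(t)$ of $V$ is defined for all $t>0$ and that $\liminf_{t\to\infty}|\Omega(X(t))|/t=0$. Then $\Omega\cdot\n P=0$ on this trajectory.
\end{proposition}
\begin{proof}
By \eqref{e:H} and \eqref{e:loc},
\begin{equation}\label{e:hel}
\begin{split}
V\cdot\n(\Omega\cdot\n P)&=\Omega\cdot\n(V\cdot\n P)=0,\\
V\cdot\n(V\cdot\Omega)&=-\Omega\cdot\n P+\tfrac12\Omega\cdot\n|V|^2=-2\,\Omega\cdot\n P.
\end{split}
\end{equation}
So, $V\cdot\Omega$ is an affine function of $t$ with slope $-2\,\Omega\cdot\n P$. Since $|V|$ is constant on the trajectory, the slope must vanish.
\end{proof}

\subsection{The normalized flow}
From here until Theorem~\ref{t:main} we assume that the solution is isodynamic and $\n P\neq0$. Locally $|V|=q(P)>0$, and we set
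\[
T=\frac{V}{|V|},\qquad h=\int\frac{dP}{q^2(P)}.
\]
The function $h$ is defined locally, up to an additive constant. The pair $T,h$ is again a localizable solution of \eqref{e:ES}, now of unit speed. We refer to connected open pieces of the level surfaces of $h$ as \emph{leaves}.

Let $(T,n,b)$ be the Frenet frame of the streamlines, $\kappa$ their curvature and $\tau$ their torsion. The momentum equation reads $\kappa n=-\n h$. Hence $\kappa>0$, the principal normal is normal to the leaves, and the streamlines are geodesics on them. Since $\curl T\times T=\kappa n$, we have
\[
\omega:=\curl T=\mu T+Y,\qquad \mu=T\cdot\omega,\qquad Y=\kappa b.
\]
The fields $T$, $Y$, $\omega$ are tangent to the leaves. We denote derivatives along them by the subscripts $s$, $\sigma$, $\rho$, respectively, so that $f_\rho=f_\sigma+\mu f_s$. Applying \eqref{e:H} and \eqref{e:hel} to $T$ we obtain
\begin{equation}\label{e:comm}
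[T,\omega]=0,\qquad \mu_s=0,\qquad\text{and hence}\quad [T,Y]=0.
\end{equation}
Thus $(s,\rho)$ can be used as local coordinates on a leaf. The last identity says that a leaf is swept out by a streamline moving with velocity $\kappa b$, which is the link with binormal motion found in \cite{schief}.

It is convenient to use the unknowns
\[
N=\kappa^2,\qquad x=\frac{N_s}{N},\qquad y=2\tau-\mu,\qquad Z=x+iy,\qquad m=|Z|^2+N.
\]
The Da Rios equations for binormal motion take the form (see Appendix)
\begin{subequations}\label{e:DR}
\begin{align}
N_\rho&=-(Ny)_s,\label{e:DR1}\\
Z_\rho&=i\left(Z_s+\tfrac12Z^2+N\right)_s-i\mu_\rho.\label{e:DR2}
\end{align}
\end{subequations}
The gradient $A=\n T$, $A_{ij}=\partial_jT_i$, satisfies
\begin{equation}\label{e:trA}
2\tr A^2=|Z|^2-\mu^2,\qquad\text{so that}\quad m=2\tr A^2+|\omega|^2.
\end{equation}
In other words, $m$ is twice the squared norm of the symmetric part of $A$. The system \eqref{e:DR} has plenty of solutions. The fact that the leaf has neighbors imposes one more equation.

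\begin{lemma}\label{l:strain}
We have $m_s=\mu_\rho$.
\end{lemma}
\begin{proof}
Differentiating the momentum equation gives $A_s+A^2=-\n^2h$, and in particular $\tr A^2=-\Delta h$. Since $|T|=1$ we have $\det A=0$. Together with $\tr A=0$ this gives $\tr A^3=3\det A=0$. Consequently,
\[
(\tr A^2)_s=-2\tr(A\,\n^2h).
\]
On the other hand, applying the Laplacian to $T\cdot\n h=0$ we obtain
\[
(\tr A^2)_s=\Delta T\cdot\n h+2\tr(A\,\n^2h).
\]
Let us add the two identities and use $\n h=T\times\omega$:
\[
2(\tr A^2)_s=-\curl\omega\cdot\n h=-\diver(\omega\times\n h)=-\diver(|\omega|^2T-\mu\omega)=-(|\omega|^2)_s+\mu_\rho.
\]
The lemma now follows from \eqref{e:trA}.
\end{proof}

\subsection{Examples}\label{s:ex}
In cylindrical coordinates, the fields
\begin{equation}\label{e:cyl}
V=v_1(r)\,\vec e_\theta+v_2(r)\,\vec e_z,\qquad P'(r)=\frac{v_1^2(r)}{r},
\end{equation}
are isodynamic solutions for arbitrary smooth profiles $v_1,v_2$. They include the tangential homogeneous flows of \cite{shv}. Their streamlines are helices, and $\kappa$, $\tau$ are constant on each leaf. In the solutions of \cite{palumbo,gavrilov} the leaves are tori of revolution, on which $\kappa$ varies. Helical relatives of these can be found in \cite{schief}. Finally, a sum of Gavrilov solutions with disjoint supports and different axes is localizable and in general has no symmetry as a whole. So, our results have to be stated for one component at a time.

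\section{Travelling wave solutions}\label{s:leaf}

In this section we solve \eqref{e:DR} together with Lemma~\ref{l:strain} on a single leaf. Let us denote
\begin{equation}\label{e:S}
\ell=\tfrac12\mu_\rho,\qquad S=Z_s+\tfrac12Z^2+N-\tfrac12m,
\end{equation}
and
\[
\gamma=\im(\bar ZS),\qquad g=\gamma+Ny,\qquad E=N\re S-|S|^2.
\]
By \eqref{e:comm} and Lemma~\ref{l:strain}, $\ell_s=0$ and $m_s=2\ell$. Directly from the definitions,
\[
\re(\bar ZS)=\tfrac12(|Z|^2)_s+\tfrac12|Z|^2x+Nx-\tfrac12mx=\tfrac12m_s.
\]
With this and \eqref{e:DR2} we have
\begin{equation}\label{e:basic}
\bar ZS=\ell+i\gamma,\qquad (Ny)_s=N\im S,\qquad Z_\rho=i(S_s-\ell).
\end{equation}

\begin{lemma}\label{l:laws}
The following two laws hold on every leaf:
\begin{align}
m_\rho&=-2g_s,\label{e:law1}\\
g_\rho&=2E_s-\ell(m+N).\label{e:law2}
\end{align}
\end{lemma}
\begin{proof}
From \eqref{e:DR1} and \eqref{e:basic},
\[
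m_\rho=-2\im(\bar ZS_s)-2\ell y-(Ny)_s.
\]
Comparing $\bar Z^2S=\bar Z(\ell+i\gamma)$ with $|Z|^2S=Z(\ell+i\gamma)$ we see that $\im(\bar Z^2S)=|Z|^2\im S-2\ell y$. So, by \eqref{e:S},
\[
\im(\bar Z_sS)=\left(\tfrac12m-N\right)\im S-\tfrac12\im(\bar Z^2S)=-\tfrac12(Ny)_s+\ell y.
\]
Hence $\im(\bar ZS_s)=\gamma_s+\frac12(Ny)_s-\ell y$, and \eqref{e:law1} follows.

In view of \eqref{e:law1}, $N_\rho-\frac12m_\rho=\gamma_s$. Differentiating \eqref{e:S} in $\rho$ we get
\[
S_\rho=iS_{ss}+iZ(S_s-\ell)+\gamma_s,
\]
and therefore
\begin{equation}\label{e:gr}
\gamma_\rho=-\re(\bar S_sS)+\ell\re S+\re(\bar ZS_{ss})+|Z|^2(\re S_s-\ell)-y\gamma_s.
\end{equation}
Since $\re(\bar ZS)$ does not depend on $s$, we have $\re(\bar ZS_{ss})=-2\re(\bar Z_sS_s)-\re(\bar Z_{ss}S)$. Let us substitute
\[
Z_s=S+\tfrac12m-N-\tfrac12Z^2,\qquad Z_{ss}=S_s+\ell-Nx-ZZ_s,
\]
and use $\re(\bar Z^2S_s+\bar Z\bar Z_sS)=\re(i\gamma_s\bar Z)=y\gamma_s$. This gives
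\[
\re(\bar ZS_{ss})=-3\re(\bar S_sS)-(m-2N)\re S_s-(\ell-Nx)\re S+y\gamma_s.
\]
Plugging it into \eqref{e:gr} we arrive at
\[
\gamma_\rho=\left(N\re S-2|S|^2\right)_s-\ell|Z|^2.
\]
Finally, by \eqref{e:DR1} and \eqref{e:basic},
\[
(Ny)_\rho=-Ny\im S+N(\re S_s-\ell)=(N\re S)_s-N\re(\bar ZS)-N\ell=(N\re S)_s-2N\ell.
\]
The sum of the last two identities is \eqref{e:law2}.
\end{proof}

In a coordinate rectangle $m$ is an affine function of $s$, with coefficients depending on $\rho$. By \eqref{e:law1}, $g$ is a polynomial in $s$ of degree at most two, and then so is $g_\rho$. We use this to remove first the slope of $m$, and then its dependence on $\rho$.

\begin{lemma}\label{l:ell}
We have $\ell=0$.
\end{lemma}
\begin{proof}
Suppose $\ell\neq0$ on a segment $\rho=\mathrm{const}$ of a coordinate rectangle. We regard $m$, $g$, $g_\rho$ as given polynomials, defined for all real $s$. By \eqref{e:basic}, $Z\neq0$ on the segment, and the pair $(N,Z)$ solves the closed system
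\begin{equation}\label{e:ode}
N_s=xN,\qquad Z_s=S+\tfrac12m-N-\tfrac12Z^2,\qquad\text{where}\quad S=\frac{\ell+i(g-Ny)}{\bar Z}.
\end{equation}
Its right hand side is real analytic in the region $Z\neq0$. Let us extend the solution to its maximal interval of existence $I$. This is a statement about \eqref{e:ode} only, and $I$ may reach beyond the fluid domain. The solution is analytic in $s$, so the identities
\[
|Z|^2+N=m,\qquad 2E_s=g_\rho+\ell(m+N)
\]
persist on all of $I$. The first equation in \eqref{e:ode} keeps $N$ positive. Hence $m>0$ on $I$. Since $m$ is affine and not constant, $I$ has a finite endpoint $s_*$.

As $s\to s_*$, the first identity shows that $N$ and $Z$ stay bounded. The second one then shows that $E$ stays bounded. From $|S|^2\leq N|S|+|E|$ we conclude that $S$ is bounded as well. But then $|Z|\geq|\ell|/|S|$ is bounded away from zero. So, the solution remains in a compact subset of the region $Z\neq0$, and can be continued past $s_*$. This is a contradiction.
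\end{proof}

Thus $\mu$ is constant on each leaf and $m_s=0$. Wherever $Z\neq0$, \eqref{e:basic} allows us to write
\begin{equation}\label{e:c}
S=icZ,\qquad c=\gamma/|Z|^2\in\R.
\end{equation}
Then $(Ny)_s=cN_s$, while $(|Z|^2)_s=-N_s$. It follows that
\begin{equation}\label{e:cg}
g=c|Z|^2+Ny,\qquad g_s=c_s|Z|^2,\qquad E=-cg.
\end{equation}
The real part of \eqref{e:S} becomes
\begin{equation}\label{e:xs}
x_s=y^2-cy-\tfrac12N.
\end{equation}

\begin{lemma}\label{l:m}
We have $m_\rho=0$.
\end{lemma}
\begin{proof}
Suppose $M=m_\rho\neq0$ on a segment $\rho=\mathrm{const}$. By \eqref{e:law1}, $g$ and $g_\rho$ are affine in $s$. By \eqref{e:law2}, $E$ is a polynomial of degree at most two. Let us shift $s$ so that $g=-Ms/2$, and restrict to an interval on which $s\neq0$. Since $g$ vanishes wherever $Z$ does, $Z\neq0$ on this interval. From \eqref{e:cg},
\[
c=c_1s+c_0+\frac{c_{-1}}{s},\qquad R:=|Z|^2=-\frac{M}{2c_s},
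\]
with constants $c_j$. So, $c$, $R$, $N=m-R$ and $x=N_s/N$ are rational functions of $s$. Substituting $y^2=R-x^2$ into \eqref{e:xs} and squaring we obtain
\begin{equation}\label{e:rat}
c^2(R-x^2)=\left(\tfrac32R-\tfrac12m-x^2-x_s\right)^2.
\end{equation}
This is an identity between rational functions, so we may let $s\to\infty$. Both $x$ and $x_s$ tend to zero, $x$ being the logarithmic derivative of a rational function. If $c_1\neq0$, then $R$ has a finite nonzero limit. The left side of \eqref{e:rat} is then unbounded, while the right side is bounded. If $c_1=0$, then $c_{-1}\neq0$, $c$ is bounded at infinity, and $R=Ms^2/(2c_{-1})$. The left side is then $O(s^2)$, while the right side is of exact order $s^4$. Either way we have a contradiction.
\end{proof}

\begin{proposition}\label{p:leaf}
On every leaf $\Sigma$ the functions $\mu$ and $m$ are constant, and one of the following holds.
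\begin{itemize}
\item[(I)] The functions $N$ and $y$ are constant on $\Sigma$.
\item[(II)] The set $\{N_s\neq0\}$ is dense in $\Sigma$, and there are constants $c,\lambda$ such that \eqref{e:xs} holds on $\Sigma$ and
\begin{equation}\label{e:wave}
N_\rho+cN_s=0,\qquad y=c+\frac{\lambda}{N}.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
The first assertion is already proved, and it implies $g_s=0$. On the set $\{Z\neq0\}$, \eqref{e:cg} gives $c_s=0$ and $E_s=0$, hence $g_\rho=0$ by \eqref{e:law2}. Furthermore, by \eqref{e:DR1} and \eqref{e:basic},
\begin{equation}\label{e:tw}
N_\rho=-cN_s,\qquad Z_\rho=iS_s=-cZ_s.
\end{equation}
So, $\partial_\rho+c\,\partial_s$ annihilates $c=(g-Ny)/|Z|^2$. This shows that $c$ is locally constant on $\{Z\neq0\}$.

We now examine the zeros of $Z$. Let $\mathcal Z=\{Z=0,\ S\neq0\}$, and take a disc around a point of $\mathcal Z$ in which $S\neq0$. If $Z$ did not vanish identically in the disc, a component of $\{Z\neq0\}$ would have a boundary point inside the disc. Since $S=icZ$ with constant $c$ on that component, we would have $S=0$ at this point, which is impossible. Hence $Z=0$ in the disc, and by \eqref{e:S}, $S=m/2>0$ there. So, $\mathcal Z$ is both open and closed. If $\mathcal Z=\Sigma$, then $y=0$, $N=m$, and we are in case (I).

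Otherwise $S=0$ at every zero of $Z$, and \eqref{e:S} gives $x_s=-m/2\neq0$ there. Near such a point $\{x=0\}$ is a smooth curve, and $\im S$ vanishes on it. So, $c=\im S/x$ extends smoothly across the curve. Thus $c$ is a smooth function on $\Sigma$ which is locally constant on a dense open set, and hence it is constant. By continuity, \eqref{e:xs}, \eqref{e:tw} and $(Ny)_s=cN_s$ hold throughout $\Sigma$. The last two show that $\lambda=N(y-c)$ is constant, which proves \eqref{e:wave}.

Finally, $N$ is locally a function of $s-c\rho$, and by \eqref{e:xs} it solves the analytic equation
\[
(\log N)_{ss}=\frac{\lambda}{N}\left(c+\frac{\lambda}{N}\right)-\frac N2.
\]
Therefore the interior of $\{N_s=0\}$ is closed in $\Sigma$. If it is empty we are in case (II). If it is all of $\Sigma$, then \eqref{e:wave} puts us in case (I).
\end{proof}

In case (II) the streamline is a filament moving without change of form. Such filaments were described by Kida \cite{kida}, and the Killing fields they carry are studied by Langer and Singer \cite{LS}. What we need is that neighboring leaves share the same Killing field.

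\section{Symmetric solutions}\label{s:sym}

To pass from one leaf to another we use the field $W=n/\kappa$. It satisfies $W\cdot\n h=-1$, so its flow takes leaves to leaves. By a \emph{box} we mean the open set $\cU$ swept out by a small disc on a leaf under this flow, over a short open time interval. The leaves of $\cU$ are discs labeled by the values of $h$ in an interval $J$, and each trajectory of $W$ in $\cU$ crosses all of them. We have the following formulas (see Appendix):
\begin{subequations}\label{e:W}
\begin{align}
[T,W]&=-T+\frac yN\,Y,\label{e:W1}\\
[Y,W]&=\mu T-\frac{y^2+\mu y+N-x_s}{N}\,Y,\label{e:W2}\\
W\cdot\n N&=2N-x_s+\tfrac12\left(x^2+3y^2+2\mu y-\mu^2\right).\label{e:W3}
\end{align}
\end{subequations}

\begin{lemma}\label{l:kill}
Suppose that a field $K=k_1(h)T+k_2(h)Y$ satisfies $K\cdot\n N=0$ and $[K,W]=0$ on a connected open set. Then $K$ is the restriction of a Killing field of $\R^3$, and $[K,V]=0$, $K\cdot\n P=0$.
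\end{lemma}
\begin{proof}
By \eqref{e:comm}, $K$ commutes with $T$ and $Y$. Since it annihilates $\kappa$, it also commutes with $b=Y/\kappa$ and $n=\kappa W$. A field that commutes with an orthonormal frame is Killing, and on a connected open set it extends uniquely to a Killing field of $\R^3$. Lastly, $P$ and $|V|$ are constant on the leaves, to which $K$ is tangent.
\end{proof}

\begin{proposition}\label{p:box}
All the leaves of a box $\cU$ are of the same type. If they are of type {\rm(I)}, then the fields satisfying the assumptions of Lemma~\ref{l:kill} in $\cU$ form a two-dimensional space. If they are of type {\rm(II)}, then these assumptions are satisfied by
\begin{equation}\label{e:K}
K=e^{3h/2}(\omega+c\,T).
\end{equation}
\end{proposition}
\begin{proof}
Suppose first that all the leaves are of type (I). Then $N$ and the coefficients in \eqref{e:W1}, \eqref{e:W2} depend on $h$ only. The condition
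\[
0=[K,W]=k_1[T,W]+k_2[Y,W]+k_1'T+k_2'Y
\]
is a linear system of two ODEs for $(k_1,k_2)$, and the claim follows.

Otherwise, the values of $h$ for which $N$ is not constant on the leaf form a nonempty open subset of $J$. Let $J'$ be one of its components, and $\cU'$ the corresponding part of the box. The constants $c$ and $\lambda$ are smooth functions of $h\in J'$, as one sees from \eqref{e:wave} near a point where $N_s\neq0$. Let
\[
\eta=\omega+c\,T=\alpha T+Y,\qquad \alpha=\mu+c.
\]
By \eqref{e:wave}, $\eta\cdot\n N=0$. Using \eqref{e:xs}, \eqref{e:wave} and $x^2=m-N-y^2$, we can rewrite \eqref{e:W3} as
\begin{equation}\label{e:Psi}
W\cdot\n N=\Psi(N,h),
\end{equation}
where $\Psi$ is a polynomial in $N$, $1/N$, $\mu$, $m$, $c$, $\lambda$. Consequently,
\[
[\eta,W]\cdot\n N=\eta\cdot\n\big(\Psi(N,h)\big)-W\cdot\n(\eta\cdot\n N)=0.
\]
The field $[\eta,W]$ is tangent to the leaves. So, on the dense set where $N_s\neq0$ it is a multiple of $\eta$. To find the multiple we compute the coefficient of $Y$ from \eqref{e:W1}, \eqref{e:W2} and \eqref{e:xs}:
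\[
\frac{\alpha y-y^2-\mu y-N+x_s}{N}=-\frac32.
\]
Thus $[\eta,W]=-\frac32\eta$ throughout $\cU'$. Since $W\cdot\n h=-1$, the field \eqref{e:K} commutes with $W$. By Lemma~\ref{l:kill} it coincides in $\cU'$ with a Killing field of $\R^3$.

It remains to show that $J'=J$. Suppose that $J'$ has an endpoint $h_0\in J$, so that the leaf $h=h_0$ is of type (I). Take a point of $\cU'$ where $N_s\neq0$, and follow the trajectory of $W$ from this point to that leaf. Along the way $c=e^{-3h/2}K\cdot T-\mu$ stays bounded, because $K$ is a fixed Killing field. Hence so do $\lambda=N(y-c)$ and $\partial_N\Psi$. By \eqref{e:W1}, \eqref{e:Psi} and $N_\sigma=-\alpha N_s$,
\[
W\cdot\n(N_s)=(W\cdot\n N)_s-[T,W]\cdot\n N=\left(\partial_N\Psi+1+\frac{\alpha y}{N}\right)N_s.
\]
This is a linear equation for $N_s$ with a bounded coefficient. So, $N_s\neq0$ at the point where the trajectory meets the leaf $h=h_0$, which is a contradiction.
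\end{proof}

\begin{theorem}\label{t:main}
Let $V,P\in C^\infty(\cD)$ be an isodynamic solution in a connected open set $\cD\subset\R^3$, with $\n P\neq0$. Then there is a nonzero Killing field $K$ of $\R^3$ such that $[K,V]=0$ and $K\cdot\n P=0$ throughout $\cD$.
\end{theorem}
\begin{proof}
In a box of type (I) we have $N_s=0$, while in a box of type (II) the set $\{N_s\neq0\}$ is dense. So, overlapping boxes have the same type, and by connectedness only one type occurs in $\cD$. Proposition~\ref{p:box} assigns to each box a space of Killing fields of $\R^3$: a two-dimensional space for type (I), and the line spanned by \eqref{e:K} for type (II). The line does not depend on the additive constant in $h$. If one box is contained in another, then the space of the larger box is contained in that of the smaller one, and so the two are equal. Hence the space is the same for all boxes in $\cD$. Any of its nonzero elements has the required properties by Lemma~\ref{l:kill}.
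\end{proof}

Combining this with Proposition~\ref{p:iso} we obtain the result for general localizable flows.

\begin{theorem}\label{t:global}
Let $V,P\in C^\infty(\cD)$ be a localizable solution. Suppose that every trajectory $X(t)$ of $V$ is defined for all $t>0$ and satisfies $\liminf_{t\to\infty}|\Omega(X(t))|/t=0$. Then the solution is symmetric on each connected component of $\{\n P\neq0\}$.
\end{theorem}

\section{Relation to Gavrilov's solutions and Grad's conjecture}

In the whole space the trajectories of a localizable solution are always complete, since the speed is constant on each of them. The symmetry then integrates to a group action.

\begin{corollary}\label{c:entire}
Let $V,P\in C^\infty(\R^3)$ be a localizable solution with bounded vorticity. Then each component $\cO$ of $\{\n P\neq0\}$, together with $V$ and $P$ on it, is invariant under a nontrivial one-parameter group of rigid motions. Every trajectory in $\{\n P=0\}$ is a rest point or an entire straight line.
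\end{corollary}
\begin{proof}
Theorem~\ref{t:global} provides a Killing field $K$ on $\cO$. Its local flow consists of isometries that preserve $P$, so $|\n P|$ is constant on the orbits of $K$ as long as they stay in $\cO$. Since $\n P=0$ on $\partial\cO$, they stay in $\cO$ forever. The last assertion was noted in Section~\ref{s:eq}.
\end{proof}

This covers, in particular, all periodic localizable flows. For compactly supported ones the conclusion is stronger.

\begin{corollary}\label{c:compact}
Let $V\in C^\infty_c(\R^3)$ be a localizable solution. Then each connected component of $\{V\neq0\}$ is invariant under rotations about some axis, and on this component $V$ and $P$ are axisymmetric.
\end{corollary}
\begin{proof}
No trajectory can be an entire straight line, so $\{V\neq0\}=\{\n P\neq0\}$. A one-parameter group of rigid motions that leaves a bounded open set invariant has no translational part. So, the groups in Corollary~\ref{c:entire} consist of rotations.
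\end{proof}

Thus localization cannot produce compactly supported flows other than disjoint superpositions of axisymmetric ones. We now turn to magnetostatic equilibria,
\begin{equation}\label{e:MHS}
\curl B\times B=\n p,\qquad \diver B=0.
\end{equation}

\begin{corollary}\label{c:grad}
Let $B,p$ be a smooth solution of \eqref{e:MHS} in a connected open set $\cD\subset\R^3$. Suppose that $\n p\neq0$, that the components of the level sets of $p$ are compact, and that $B\cdot\n|B|^2=0$. Then $\cD$, $B$ and $p$ are invariant under rotations about an axis.
\end{corollary}
\begin{proof}
The pair $V=B$, $P=-p-\frac12|B|^2$ is a localizable solution of \eqref{e:ES}, and $B\neq0$ by \eqref{e:MHS}. Every field line stays on a compact level surface of $p$. So, it is complete, $\curl B$ is bounded on it, and it is not a straight line. The last fact shows that $\n P\neq0$ in $\cD$. By Theorem~\ref{t:global} there is a nonzero Killing field that preserves $B$ and $P$, and hence $p$. Being tangent to the compact level surfaces, it leaves them invariant and generates a group of rotations.
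\end{proof}

\begin{remark}
The assumption on the trajectories in Theorem~\ref{t:global} is used only to conclude that $\Omega\cdot\n P=0$. So, a localizable solution with $\n P\neq0$ and no symmetry, if one exists, must have streamlines on which the helicity density $V\cdot\Omega$ changes at a constant nonzero rate. We do not know whether this can happen locally.
\end{remark}

\section{Appendix: frame identities}

Here we derive \eqref{e:DR}, \eqref{e:trA} and \eqref{e:W}. The Frenet equations are $T_s=\kappa n$, $n_s=-\kappa T+\tau b$, $b_s=-\tau n$. The relation $[T,Y]=0$ means that
\[
T_\sigma=(\kappa b)_s=\kappa_sb-\kappa\tau n.
\]
From $(\kappa n)_\sigma=T_{\sigma s}$, and then from the $b$-component of $n_{s\sigma}=n_{\sigma s}$, we obtain the classical Da Rios equations
\[
N_\sigma=-2(N\tau)_s,\qquad n_\sigma=\kappa\tau T+wb,\qquad \tau_\sigma=\left(w+\tfrac12N\right)_s,
\]
where $w=\kappa_{ss}/\kappa-\tau^2$. In our variables,
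\begin{equation}\label{e:w}
2w=x_s+\tfrac12x^2-\tfrac12(y+\mu)^2.
\end{equation}
Since $\mu_s=0$, the equation for $N$ gives \eqref{e:DR1}. Next,
\[
\begin{split}
x_\rho&=(N_\rho/N)_s=-(y_s+xy)_s,\\
y_\rho&=2\tau_\sigma+\mu y_s-\mu_\rho=\left(x_s+\tfrac12(x^2-y^2)+N\right)_s-\mu_\rho,
\end{split}
\]
which are the real and imaginary parts of \eqref{e:DR2}.

Using $|T|=1$, $\diver T=0$ and $\mu=b\cdot\n_nT-n\cdot\n_bT$, we find the full gradient of $T$:
\begin{equation}\label{e:grad}
\n_TT=\kappa n,\qquad \n_bT=-\tau n+\tfrac x2\,b,\qquad \n_nT=-\tfrac x2\,n+(\mu-\tau)b.
\end{equation}
Hence $\tr A^2=\frac12x^2-2\tau(\mu-\tau)=\frac12(|Z|^2-\mu^2)$. Together with $|\omega|^2=\mu^2+N$ this is \eqref{e:trA}.

We have $\diver(\kappa n)=-\Delta h=\tr A^2$ and $\diver n=-\kappa+w/\kappa$. Therefore
\begin{equation}\label{e:nk}
\n_n\kappa=\tfrac12(|Z|^2-\mu^2)+N-w.
\end{equation}
Since $W\cdot\n N=2\n_n\kappa$, \eqref{e:nk} and \eqref{e:w} give \eqref{e:W3}.

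Finally, $[T,W]$ and $[Y,W]$ are tangent to the leaves, because $T$ and $Y$ annihilate $h$ and $W\cdot\n h=-1$. Their components follow from \eqref{e:grad} and the formulas for $n_s$, $n_\sigma$:
\[
[T,W]=-T+\frac{2\tau-\mu}{\kappa}\,b,\qquad [Y,W]=\mu T+\frac{w-\n_n\kappa}{\kappa}\,b.
\]
The first is \eqref{e:W1}. The second is \eqref{e:W2}, since $\n_n\kappa-w=y^2+\mu y+N-x_s$ by \eqref{e:w} and \eqref{e:nk}.

\end{document}
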